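\documentclass[12pt]{amsart}
\usepackage[a4paper, margin=30mm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mhm}{\mathrm{MHM}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Harm}{Harm}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
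\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[The Schmid--Vilonen conjecture]{Hodge modules on flag varieties and the Schmid--Vilonen conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cB$ be the flag variety of a complex reductive group and $\cM$ a polarized $\lambda$-twisted Hodge module on $\cB$. Schmid and Vilonen conjectured that, for $\lambda+\rho$ dominant, the Hodge filtration and the integral of the polarization make $\Gamma(\cB,\cM)$ a polarized Hodge structure. Our first main result proves this conjecture, with no equivariance assumption, and finds its exact range of validity: the conclusion holds for all $\cM$ if and only if $\langle\lambda+\rho,\check\alpha\rangle>-1$ for every positive coroot $\check\alpha$. Our second main result extends the Davis--Vilonen vanishing theorem for the Hodge filtration to the same range. As a consequence, the polarized Jantzen theorem of Davis and Vilonen holds for the standard representations of a real group themselves, and not only for their localizations.
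\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper determines the signature of the invariant Hermitian form on each piece of the Hodge filtration of a representation of a reductive Lie algebra.

The question comes from the approach of Schmid and Vilonen \cite{SV} to the unitary dual of a real reductive group. Let $G$ be a connected complex reductive group with Lie algebra $\mf g$, flag variety $\cB$, base affine space $\tilde\cB$ and abstract Cartan $H$. For real $\lambda\in\mf h^*_{\mb R}$, let $\cM$ be a $\lambda$-twisted Hodge module on $\cB$ with polarization $S$. The $\mf g$-module $\Gamma(\cM)$ has a Hodge filtration by finite dimensional subspaces $F_p=\Gamma(\cB,F_p\cM)$. Integrating $S$ gives a Hermitian form $\Gamma(S)$, invariant under a compact real form of $\mf g$. The main conjecture of \cite{SV} (Conjecture 5.12 there) asserts that, for $\lambda+\rho$ dominant, $\Gamma(S)$ is definite on $F_p\cap F_{p-1}^\perp$ with a sign that alternates with $p$.

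Davis and Vilonen \cite{DV1} proved that the Jantzen forms of a standard Hodge module are polarizations. On global sections, they proved that $\Gamma(S)$ is definite on the lowest piece of the Hodge filtration, and that for an irreducible Harish-Chandra module this piece contains the minimal $K$-types. The full conjecture has been checked for $\mathrm{SL}(2,\mb R)$ \cite{SV2}, for antidominant Verma modules and discrete series \cite{CA}, and for tempered representations \cite{DV2}. The strongest general result that we know is \cite[Theorem 1.9]{DV3}: for Harish-Chandra modules, the signature of $\Gamma(S)$ on each whole $K$-isotypic component is the predicted one. This suffices for a unitarity criterion. It does not show that $\Gamma(S)$ is non-degenerate on $F_p$, so it gives no Hodge decomposition, and it does not apply outside the Harish-Chandra setting. The full statement is recorded as open in \cite[Conjecture 5.7]{DV3}.

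Our first main theorem settles the conjecture. Consider the open convex set
\[
\cC=\{\lambda\in\mf h^*_{\mb R}\mid \langle\lambda+\rho,\check\alpha\rangle>-1\text{ for all }\alpha\in\Phi_+\}.
\]
It contains every $\lambda$ with $\lambda+\rho$ dominant.

\begin{thm}\label{thm:intro1}
Let $\lambda\in\cC$ and let $(\cM,S)$ be a polarized $\lambda$-twisted Hodge module of weight $w$. Then, for every $p$, the form $\Gamma(S)$ is non-degenerate on $F_p$, and
\[
(-1)^{p+w-\dim\tilde\cB}\,\Gamma(S)\quad\text{is positive definite on}\quad F_p\cap F_{p-1}^\perp .
\]
For every real $\lambda\notin\cC$, this conclusion fails for a Hodge module supported at a point.
\end{thm}

This appears below as Theorem \ref{thm:main1}. Its proof also gives our second main theorem, which is Theorem \ref{thm:main2} below.

\begin{thm}\label{thm:intro2}
If $\lambda\in\cC$, then $H^i(\cB,F_p\cM)=0$ for all $i>0$, all $p$ and all $\lambda$-twisted mixed Hodge modules $\cM$.
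\end{thm}

For $\lambda+\rho$ dominant this is \cite[Theorem 1.3]{DV3}. Our proof does not use that result.

For real groups, the two theorems strengthen \cite[Theorem 1.2]{DV1} and \cite[Proposition 4.7]{DV1} as follows. Let $K\subset G$ be the fixed group of an involution, and let $\gamma$ be an irreducible equivariant $\lambda$-twisted local system on a $K$-orbit of codimension $c$.

\begin{cor}\label{cor:intro1}
If $\lambda\in\cC$, then each Jantzen quotient $\Gr^J_{-k}\Gamma(j_!\gamma)$, with its Hodge filtration and Jantzen form, is a polarized Hodge structure of weight $-c-k$.
\end{cor}

\begin{cor}\label{cor:intro2}
Suppose that $\lambda+\rho$ is dominant and $V=\Gamma(j_{!*}\gamma)\neq0$. Then the Hodge filtration of $V$ has a canonical splitting $V=\bigoplus_{p\geq c}V_p$ into finite dimensional $K$-modules. The splitting is orthogonal for the $c$-form of \cite{ALTV}, and this form is $(-1)^{p-c}$-definite on $V_p$.
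\end{cor}

Every irreducible Harish-Chandra module with real infinitesimal character arises in this way, so Corollary \ref{cor:intro2} is \cite[Conjecture 1.10]{SV}.

The main idea of the proof is to regard the sheaf of differential operators as a polarized variation of Hodge structure $\cV$ of infinite rank. Its fibers are Verma modules, polarized by the Shapovalov form, and $\Gamma(\cM)$ is the de Rham cohomology of $\cM\otimes\cV$. Each Hodge type involves only a bundle of finite rank, so harmonic theory applies. When the local monodromies of $\cM$ have no eigenvalue $1$, the conjecture becomes the Hodge--Riemann relation for $L^2$ harmonic forms. A general $\cM$ is a Jantzen quotient of a limit of such modules, and the limit gives semidefiniteness. We then vary the compact form of $G$ and obtain definiteness from the strong maximum principle on the symmetric space of $G$.

Several of the tools are borrowed. Harmonic theory for variations of finite rank is due to Deligne and Zucker \cite{Z}, and in higher dimension to Cattani--Kaplan--Schmid \cite{CKS} and Kashiwara--Kawai \cite{KK}. Our use of logarithmic weights follows \cite{DH,De}, and our decay estimate follows the method of Agmon \cite{A}. Deforming by powers of a boundary equation and crossing walls with Jantzen forms is the method of \cite{ALTV,DV1,DV3}.

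We use the same foundations as \cite{DV1}: algebraic complex mixed Hodge modules \cite{SS}, obtained from Saito's theory \cite{S1,S2} with real exponents allowed, as in \cite[Appendix A]{DV1}. Results of Saito are quoted in that form.

The theorems are formulated in \S\S\ref{sec:first}--\ref{sec:second}, where the corollaries are also deduced. We treat a point in \S\ref{sec:point} and generic monodromy in \S\ref{sec:generic}. The proofs are completed in \S\ref{sec:proof2} and \S\ref{sec:proof1}.

\section{The first main theorem}\label{sec:first}

We fix conventions for twisted Hodge modules in \S\ref{subsec:twisted}, describe the form $\Gamma(S)$ in \S\ref{subsec:forms}, and state the theorem in \S\ref{subsec:statement}.

\subsection{Twisted Hodge modules}\label{subsec:twisted}

Our conventions are those of \cite[\S 2]{DV1}. The roots of the Borel subalgebra $\mf b_x$ at $x\in\cB$ are negative, $\cD_\lambda$ acts on the line bundle $\cL_\lambda$ when $\lambda$ is integral, and $\omega_\cB=\cL_{-2\rho}$. The category $\mhm_\lambda(\cB)$ is a full subcategory of $\mhm(\tilde\cB)$, so weights include a shift by $\dim H$. Hermitian forms are conjugate-linear in the second variable, and we omit the bar on it.

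A \emph{chart} is a Zariski open subset of $\cB$ with a section of $\tilde\cB\to\cB$. In a chart, $\cD_\lambda$ becomes the ordinary sheaf of differential operators, and a polarized twisted Hodge module becomes an ordinary one. A change of section tensors it with a unitary local system of rank one. The filtered $\mc O_\cB$-module is unchanged, while $S$ is multiplied by a transition function of the $G$-equivariant real line bundle $|\cL_\lambda|^2$, which is defined for all real $\lambda$. Thus $S$ takes values in distribution sections of $|\cL_\lambda|^2$. Twisted variations of Hodge structure on varieties mapping to $\cB$ are understood in the same way.

We use two standard facts. First, the functors $F_p$ are exact on mixed Hodge modules. Second, a polarized Hodge module is an orthogonal sum of polarized Hodge modules whose underlying $\cD$-modules are irreducible. This follows from the decomposition by strict support and \cite[Proposition 1.13]{Del}. We call such summands \emph{irreducible}.

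\subsection{Hermitian forms on global sections}\label{subsec:forms}

Fix a compact real form $U_{\mb R}\subset G$, and an invariant symmetric form $(\,,\,)$ on $\mf g$ that is negative definite on $\mf u_{\mb R}$. Distribution sections of $|\cL_\lambda|^2$ pair with smooth sections of
\[
\mc E_\lambda=|\cL_{-\lambda}\otimes\omega_\cB|^2 .
\]
This bundle has a positive $U_{\mb R}$-invariant section $\kappa=\kappa_\lambda$, unique up to scale. The form of \cite[Proposition 5.10]{SV} and \cite[\S 4.3]{DV1} is, up to a positive constant,
\[
\Gamma(S)(v,v')=\langle\kappa,S(v,v')\rangle .
\]

\subsection{Statement}\label{subsec:statement}

\begin{defn}
Let $V$ be a vector space with a Hermitian form $S$ and an exhaustive increasing filtration by finite dimensional subspaces $F_p$, zero for $p\ll0$. Put $V_p=F_p\cap F_{p-1}^\perp$. We call $(V,F,S)$ a \emph{polarized Hodge structure of weight $k$} if, for every $p$, the form $S$ is non-degenerate on $F_p$ and $(-1)^{p+k}S$ is positive definite on $V_p$.
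\end{defn}

In this case $V=\bigoplus_pV_p$, and the signs agree with \cite[\S 3.1]{DV1}.

\begin{thm}\label{thm:main1}
For $\lambda\in\mf h^*_{\mb R}$, the following are equivalent.
\begin{enumerate}
\item\label{itm:a} $\lambda\in\cC$.
\item\label{itm:b} For every polarized Hodge module $(\cM,S)$ of weight $w$ in $\mhm_\lambda(\cB)$, the triple $(\Gamma(\cM),F,\Gamma(S))$ is a polarized Hodge structure of weight $w-\dim\tilde\cB$.
\end{enumerate}
\end{thm}

Tensoring with the Hodge structure $\mb C^{0,q}$ adds $q$ to $w$, multiplies $S$ by $(-1)^q$ and leaves $F$ unchanged. In proving \eqref{itm:b} we may therefore take $\cM$ irreducible of any convenient weight.

\section{The second main theorem}\label{sec:second}

Here we state the vanishing theorem and combine it with Theorem \ref{thm:main1} to obtain the corollaries of the introduction.

\subsection{Statement}

\begin{thm}\label{thm:main2}
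Let $\lambda\in\cC$ and $\cM\in\mhm_\lambda(\cB)$. Then $H^i(\cB,F_p\cM)=0$ for all $i>0$ and all $p$. In particular, $\cM\mapsto F_p\Gamma(\cM)$ is exact.
\end{thm}

\subsection{Consequences for real groups}

Let $\gamma$ be as in the introduction, with its Hodge structure of type $(0,0)$, and choose $U_{\mb R}$ stable under the involution defining $K$.

\begin{proof}[Proof of Corollary \ref{cor:intro1}]
By \cite[Theorem 3.2]{DV1}, the Hodge module $\Gr^J_{-k}j_!\gamma$ is pure of weight $\dim\tilde\cB-c-k$ and is polarized by its Jantzen form. By Theorem \ref{thm:main2}, its space of global sections is $\Gr^J_{-k}\Gamma(j_!\gamma)$ with the induced filtration. The Jantzen form on this space is the integral of the one on the sheaf. Now apply Theorem \ref{thm:main1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro2}]
The $c$-form is a positive multiple of $\Gamma(S)$ by \cite[Corollary 1.4]{DV1}, so Theorem \ref{thm:main1} gives the splitting and the signs. The group $K\cap U_{\mb R}$ preserves both the form and the filtration. Hence it, and therefore $K$, preserves each $V_p$.
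\end{proof}

\section{Proof of Theorem \ref{thm:main1} for a point}\label{sec:point}

We construct the variation $\cV$ in \S\ref{subsec:V} and decide when it is polarized in \S\ref{subsec:verma}. In \S\ref{subsec:density} we deduce a density statement needed at the end of the paper.

\subsection{The sheaf \texorpdfstring{$\cV$}{V}}\label{subsec:V}

Let $\cV=\cD_{-\lambda}\otimes_{\mc O_\cB}\omega_\cB^{-1}$, filtered by order. Locally in the analytic topology, this is the sheaf of differential operators from $\cL_{-\lambda}\otimes\omega_\cB$ to $\cL_{-\lambda}$. Under left multiplication, it is a union of vector bundles $F_q\cV$ with a $(-\lambda)$-twisted flat connection satisfying Griffiths transversality. It also has a commuting left action of $\cD_\lambda$, given by $R\cdot P=P\circ R^t$, where $R^t$ is the transposed operator.

A smooth section $\eta$ of $\mc E_\lambda$ defines a flat sesquilinear pairing on $\cV$,
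\[
S^\eta(P,P')=P\,\overline{P'}\,\eta ,
\]
with values in smooth sections of $|\cL_{-\lambda}|^2$. It satisfies
\begin{equation}\label{eq:transpose}
S^\eta(R\cdot P,P')=S^{R^t\eta}(P,P'),
\end{equation}
and similarly in the second variable. We put $S_\cV=S^\kappa$. For example, on $\mb P^1$ the section $\kappa$ is $(1+|z|^2)^{-\lambda-2}$, and at $z=0$ we have
\[
S_\cV(\partial^k,\partial^k)=(-1)^kk!\,(\lambda+2)(\lambda+3)\cdots(\lambda+k+1).
\]

\subsection{The signature on a fiber}\label{subsec:verma}

Fix $x\in\cB$ and let $T$ be the maximal torus with compact form $U_{\mb R}\cap B_x$. The fiber $V=\cV_x$ consists of the functionals $u\mapsto(Pu)(x)$ on germs of sections of $\cL_{-\lambda-2\rho}$, and $\mf g$ acts on it through $\cD_\lambda$. The evaluation functional $\delta$ is a $\mf b_x$-eigenvector of weight $\lambda+2\rho$. Since $\mf g/\mf b_x=T_x\cB$, we get
\[
V=U(\mf g)\otimes_{U(\mf b_x)}\mb C_{\lambda+2\rho},
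\]
with the Poincar\'e--Birkhoff--Witt filtration. The form $S_\cV$ is $\mf u_{\mb R}$-invariant because $\kappa$ is. We normalize it by $S_\cV(\delta,\delta)=1$, so it is the Hermitian Shapovalov form.

For $\lambda+\rho$ dominant, the next result is the case of antidominant Verma modules, which is treated in \cite{CA}.

\begin{prop}\label{prop:verma}
The triple $(V,F,S_\cV)$ is a polarized Hodge structure of weight $0$ if and only if $\lambda\in\cC$.
\end{prop}

\begin{proof}
For $\alpha\in\Phi_+$ choose root vectors $e_\alpha,f_\alpha$ of weights $\alpha,-\alpha$ with $(e_\alpha,f_\alpha)=1$ and $f_\alpha=-\bar e_\alpha$, the bar being conjugation with respect to $\mf u_{\mb R}$. They are adjoint for $S_\cV$. The ordered monomials $e^I\delta$ with $|I|\leq p$ form a basis of $F_pV$, and $f_\alpha$ preserves $F_pV$. Let $V[\beta]$ be the weight space of weight $\lambda+2\rho+\beta$. These spaces are finite dimensional and mutually orthogonal. By Shapovalov's formula \cite[\S 5.8]{H}, the determinant of $S_\cV$ on $V[\beta]$ in the monomial basis is
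\begin{equation}\label{eq:shap}
C_\beta\prod_{\alpha\in\Phi_+}\prod_{r\geq1}\bigl(\langle\lambda+\rho,\check\alpha\rangle+r\bigr)^{\dim V[\beta-r\alpha]},
\end{equation}
with $C_\beta\neq0$ independent of $\lambda$. In particular, $V$ is irreducible for $\lambda\in\cC$.

We show by induction on the height of $\beta$ that $V[\beta]$ is polarized for all $\lambda\in\cC$. The case $\beta=0$ is clear. Let $\beta\neq0$, and suppose that $v\in F_pV[\beta]$ is orthogonal to $F_pV$. Since $e_\alpha F_{p-1}\subset F_p$, we have $f_\alpha v\in V[\beta-\alpha]_p$. The operator $\sum_\alpha e_\alpha f_\alpha$ differs from half the Casimir by an element of $U(\mf t)$, so it acts on $V[\beta]$ by a scalar $a$. Therefore
\[
\sum_\alpha S_\cV(f_\alpha v,f_\alpha v)=a\,S_\cV(v,v)=0 .
\]
By induction $S_\cV$ is $(-1)^p$-definite on each $V[\beta-\alpha]_p$, so $f_\alpha v=0$ for all $\alpha$. Irreducibility gives $v=0$.

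Thus $S_\cV$ is non-degenerate on $F_pV[\beta]$ for all $\lambda$ in the connected set $\cC$, and its signature there is constant. We compute it at $\lambda=t\rho$ with $t\to\infty$. To evaluate $S_\cV(e^I\delta,e^J\delta)$, one commutes the $f$'s past the $e$'s. A factor of $t$ arises only from an iterated bracket lying in $\mf t$, and each such bracket uses at least one $e$ and one $f$. So the degree in $t$ is at most $\min(|I|,|J|)$. When $|I|=|J|$, this degree is attained only by pairing every $e_\alpha$ with an $f_\alpha$. Hence
\[
\lim_{t\to\infty}t^{-(|I|+|J|)/2}S_\cV(e^I\delta,e^J\delta)=\delta_{IJ}\,(-1)^{|I|}\prod_\alpha I_\alpha!\,(\rho,\alpha)^{I_\alpha}.
\]
Comparing the signatures on $F_pV[\beta]$ and $F_{p-1}V[\beta]$ shows that $S_\cV$ is $(-1)^p$-definite on $V[\beta]_p$.

Now let $\lambda\notin\cC$. The sign of the determinant of a polarization on $V[\beta]$ is fixed by the Hodge numbers, and by the case just proved it is the sign of $C_\beta$. Take for $\beta$ a positive root of least height with $\langle\lambda+\rho,\check\beta\rangle\leq-1$. The factor $\langle\lambda+\rho,\check\beta\rangle+1\leq0$ occurs in \eqref{eq:shap} with exponent one. Every other factor that occurs belongs to a root of smaller height, so it is positive. The determinant is thus zero or has the wrong sign.
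\end{proof}

\begin{proof}[Proof that \eqref{itm:b} implies \eqref{itm:a} in Theorem \ref{thm:main1}]
Let $\cM$ be the pushforward of the rank one variation of type $(0,0)$ on $\{x\}$, with generator $m$. Then $S(m,m)$ is a positive multiple of the Dirac distribution, so $\Gamma(S)(Rm,R'm)$ is a fixed positive multiple of $(R^t\overline{R'^t}\kappa)(x)$. Hence $(\Gamma(\cM),\Gamma(S))$ is $(V,S_\cV)$ with the filtration shifted by $\dim\cB$, and Proposition \ref{prop:verma} applies.
\end{proof}

\subsection{Translates of \texorpdfstring{$\kappa$}{kappa}}\label{subsec:density}

The next lemma is a case of the theorem of Kostant and Helgason on cyclicity of the spherical vector. We derive it from Proposition \ref{prop:verma}.

\begin{lem}\label{lem:dense}
Let $\lambda\in\cC$. A distribution section of $|\cL_\lambda|^2$ that annihilates $g\kappa$ for all $g\in G$ is zero.
\end{lem}

\begin{proof}
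Differentiating in $g$ shows that the distribution annihilates $U(\mf g)\kappa$, where $\mf g$ acts by holomorphic differential operators. The map $u\mapsto u\kappa$ is $U_{\mb R}$-equivariant. If $u\kappa=0$, then $u^t$ annihilates $V$, by \eqref{eq:transpose} and the non-degeneracy of $S_\cV$. So $U(\mf g)\kappa$ has $U(\mf g)/\mathrm{Ann}(V)$ as a quotient. By theorems of Duflo and Kostant \cite[\S\S 8.2--8.4]{Dix}, the annihilator of a Verma module is centrally generated, and each irreducible $G$-module $L$ occurs in this quotient with multiplicity $\dim L^T$. That is also its multiplicity in $C^\infty(\cB,\mc E_\lambda)\cong C^\infty(U_{\mb R}/(T\cap U_{\mb R}))$. Hence $U(\mf g)\kappa$ contains all $U_{\mb R}$-finite sections, and these are dense.
\end{proof}

\section{Proof of Theorems \ref{thm:main1} and \ref{thm:main2} for generic monodromy}\label{sec:generic}

In \S\ref{subsec:log} we express global sections through a logarithmic de Rham complex with coefficients in $\cV$. We set up harmonic theory in \S\ref{subsec:harmonic} and prove the basic estimate in \S\ref{subsec:estimate}. The cohomology is identified with harmonic forms in \S\ref{subsec:cohomology}, and the form $\Gamma(S)$ with the intersection form in \S\ref{subsec:polarization}.

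\subsection{The logarithmic complex}\label{subsec:log}

Let $\cM\in\mhm_\lambda(\cB)$ be irreducible and polarized, with support $Z$ of dimension $d$ and codimension $c$. Choose an ample $\cL_\varphi$ and $f\in H^0(\cB,\cL_\varphi)$, with non-vanishing locus $U$, so that $Q=Z\cap U$ is smooth and non-empty and $\cM|_U$ is the pushforward of a polarized $\lambda$-twisted variation $\cH$ on $Q$. The inclusion $j\colon Q\to\cB$ is affine and $\cM=j_{!*}\cH$. We normalize $\cH$ to have pointwise weight $0$, so that $w-\dim\tilde\cB=-c$.

Choose a smooth projective compactification $\tilde\jmath\colon Q\to Y$ such that $E=Y-Q=\bigcup E_i$ has simple normal crossings and $j$ extends to $\pi\colon Y\to\cB$. Then $E$ is the zero set of $\pi^*f$. Near a point of $E$ we use coordinates with $E=\{z_1\cdots z_l=0\}$, and the model metric
\[
\omega_P=i\partial\bar\partial\psi,\qquad \psi=-\sum_{i\leq l}\log(-\log|z_i|^2)+\sum_{i>l}|z_i|^2 .
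\]
Let $\cH^{\geq a}$ and $\cH^{>a}$ be the Deligne extensions to $Y$ whose residues have eigenvalues in $[a,a+1)$ and $(a,a+1]$, with the induced Hodge filtrations. They do not depend on the chart. We use the following known results.

\begin{enumerate}
\item[(H1)] The Higgs field of $\cH$ is bounded for the Hodge metric and $\omega_P$ \cite[Proposition 4.1]{Mo}.
\item[(H2)] The sheaf $\Gr^F_q\cH^{\geq a}$ is locally free. It consists of the sections of $\Gr^F_q\cH$ whose Hodge norm is $O(|z_1\cdots z_l|^{a-\epsilon})$ for all $\epsilon>0$ (\cite[Theorem A]{De} and the paragraph following it).
\item[(H3)] The logarithmic de Rham complexes of $\cH^{\geq0}$ and $\cH^{>0}$ map by natural $\Omega_Y^\bullet$-linear filtered quasi-isomorphisms to the de Rham complexes of $\tilde\jmath_*\cH$ and $\tilde\jmath_!\cH$ respectively \cite[\S 3.b, in particular 3.11]{S2}.
\end{enumerate}

The twists of $\cH$ and $\pi^*\cV$ cancel. We therefore have an untwisted de Rham complex $\cK_*=\cK_*(\cH)$ on $Y$, in degrees $0,\dots,d$, with
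\[
F_p\cK_*^a=\Omega^a_Y(\log E)\otimes F_{p+a-d}(\cH^{\geq0}\otimes\pi^*\cV).
\]
Define $\cK_!$ in the same way using $\cH^{>0}$.

\begin{lem}\label{lem:log}
There are isomorphisms, compatible as $p$ varies,
\[
R\pi_*F_p\cK_*\cong F_{p+c}\,j_*\cH[-d],\qquad R\pi_*F_p\cK_!\cong F_{p+c}\,j_!\cH[-d].
\]
The action of $\cD_\lambda$ on the right is induced by its action on $\cV$.
\end{lem}

\begin{proof}
Work in a chart. By definition, the direct image of a filtered left $\cD_Y$-module $\cN$ is $R\pi_*$ of the de Rham complex of $\cN\otimes\pi^*\cV$, with the shifts indicated. For $\cN=\tilde\jmath_*\cH$ this direct image is strict \cite[Theorem 2.14]{S2}. Its only cohomology is $j_*\cH$, since $j$ is an affine immersion.

It remains to see that the map of (H3) is still a filtered quasi-isomorphism after tensoring with $\pi^*\cV$. Pass to $\Gr^F_p$ and filter by the degree in $\Gr^F\cV$. This filtration is finite. On its graded pieces we get the $\mc O_Y$-linear quasi-isomorphisms from (H3), tensored with the vector bundles $\pi^*\Gr^F_q\cV$, as required. All maps used commute with changes of chart. The proof for $j_!$ is the same.
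\end{proof}

Call $\cH$ \emph{generic} if its monodromy around each $E_i$ has no eigenvalue $1$. Then $\cK_!=\cK_*=:\cK$ and $j_!\cH=\cM=j_*\cH$. The rest of this section proves the following.

\begin{prop}\label{prop:generic}
Let $\lambda\in\cC$ and let $\cH$ be generic. Then $H^i(\cB,\Gr^F_p\cM)=0$ for all $i>0$ and all $p$, and $(\Gamma(\cM),F,\Gamma(S))$ is a polarized Hodge structure of weight $-c$.
\end{prop}

We compute coherent cohomology in the analytic topology. By genericity we can fix $\delta_0>0$ with $\cH^{\geq-\delta_0}=\cH^{\geq0}=\cH^{\geq\delta_0}$.

\subsection{Harmonic forms}\label{subsec:harmonic}

Let $\sigma_i$ be the canonical section of $\mc O_Y(E_i)$, with a smooth metric for which $y_i=-\log|\sigma_i|^2\geq1$. Put
\[
|\sigma|=\prod_i|\sigma_i|,\qquad \tau=\prod_iy_i,\qquad y=1+\sum_iy_i .
\]
Give $Q$ the K\"ahler form $\omega_0-\epsilon\, i\partial\bar\partial\log\tau$, where $\omega_0$ is a K\"ahler form on $Y$ and $\epsilon>0$ is small. This is the usual metric of Poincar\'e type; see \cite{Ko}. It is complete, has finite volume, is locally equivalent to $\omega_P$, and satisfies $|dy|\leq Cy$. Its connection matrix and curvature are bounded in the frame $z_i\log|z_i|^2\,\partial_i$ $(i\leq l)$, $\partial_i$ $(i>l)$, because the metric coefficients in this frame have bounded derivatives along the frame.

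Let $\cW=\cH\otimes\pi^*\cV$ on $Q$, with flat connection $D$ and flat form $S_\cW=S_\cH\otimes S_\cV$. By Proposition \ref{prop:verma}, there is a smooth orthogonal decomposition $\cW=\bigoplus_q\cW_q$ into bundles $\cW_q\cong\Gr^F_q\cW$ of finite rank, and $(-1)^qS_\cW$ is a Hermitian metric on $\cW_q$. Transversality and flatness of $S_\cW$ give
\[
D=\partial+\bar\partial+\theta+\theta^\dagger .
\]
Here $\nabla=\partial+\bar\partial$ is the Chern connection of each $\Gr^F_q\cW$, the operator $\theta$ is a holomorphic $1$-form mapping $\cW_q$ to $\cW_{q+1}$, and $\theta^\dagger$ is its adjoint. The data on $\pi^*\cV$ extend smoothly across $E$. Together with (H1), this shows that $\theta$, $\theta^\dagger$ and the curvature $-[\theta,\theta^\dagger]$ of $\nabla$ are bounded on each $\cW_q$. We never need a bound uniform in $q$.

The space of $k$-forms of \emph{level} $p$ is
\[
A^k_p=\bigoplus_{a+b=k}A^{a,b}(Q,\cW_{p+a-d}).
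\]
For fixed $p$ these are the sections of a bundle of finite rank. All forms below have components in finitely many levels. The operator $D''=\bar\partial+\theta$ preserves the level and $D'=\partial+\theta^\dagger$ lowers it by one. Let $\Lambda$ be the adjoint of the Lefschetz operator. The K\"ahler identities
\[
D'^*=i[\Lambda,D''],\qquad D''^*=-i[\Lambda,D']
\]
hold exactly as in \cite[\S 2]{Z}, since each of their components involves at most two of the bundles $\cW_q$. Together with $D^2=0$, they imply
\[
\Delta:=[D'',D''^*]=[D',D'^*]=\tfrac12[D,D^*],\qquad [D'',D'^*]=0,\qquad[\Delta,\Lambda]=0,
\]
with graded commutators. In particular, $\Delta$ is an elliptic operator on each $A^k_p$.

Let $\Harm^k_p$ be the space of $L^2$ forms in $A^k_p$ killed by $\Delta$, and let $\Phi$ be the orthogonal projection onto harmonic forms, taken level by level. Completeness of $Q$ has the usual consequences \cite[Chapter VIII, \S 3]{Dem}. Harmonic forms are killed by $D'$, $D''$ and their adjoints. Integration by parts is valid for $L^2$ forms with $L^2$ derivatives. Compactly supported forms are dense in $\mathrm{Dom}\,D''\cap\mathrm{Dom}\,D''^*$ for the graph norm.

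\subsection{An estimate at the boundary}\label{subsec:estimate}

\begin{lem}\label{lem:hardy}
For each $p$ there is a constant $C$ such that every compactly supported $u\in A^k_p$ satisfies
\[
\|yu\|^2+\|\nabla u\|^2\leq C\bigl(\|D''u\|^2+\|D''^*u\|^2+\|u\|^2\bigr).
\]
Here $\nabla$ includes the Levi-Civita connection on forms.
\end{lem}

\begin{proof}
The bound on $\|\nabla u\|$ follows from the Weitzenb\"ock formula for $\bar\partial+\bar\partial^*$, since $\theta$ and all the curvatures involved are bounded.

In a small polydisc, consider a circle $\ell$ on which $z_i=re^{\sqrt{-1}t}$ for some $i\leq l$, the other coordinates being fixed. Its length is $O(1/y_i)$. We claim that for small $r$ the eigenvalues of the holonomy of $\nabla$ around $\ell$ are uniformly bounded away from $1$.

The holonomies on forms and on each $\pi^*\Gr^F_q\cV$ are $1+O(1/y_i)$, since their connection matrices are bounded in single-valued frames. On $\cH$, the unitary connection $\nabla$ differs from the flat connection by a bounded $1$-form, by (H1). Its holonomy therefore differs from the monodromy by $O(1/y_i)$ in the Hodge norm, and so do the coefficients of the two characteristic polynomials. The characteristic polynomial of the monodromy is independent of $\ell$ and does not vanish at $1$. This proves the claim.

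Fourier expansion along $\ell$ now gives
\[
\int_\ell|u|^2\,dt\leq C\int_\ell|\nabla_{\partial_t}u|^2\,dt\leq C'(\log r)^{-2}\int_\ell|\nabla u|^2\,dt .
\]
Multiply by $(\log r)^2$ and integrate over the remaining variables, using the rotation invariant volume form of $\omega_P$. Summing over $i$ and over finitely many polydiscs covering $E$ gives $\|yu\|^2\leq C(\|\nabla u\|^2+\|u\|^2)$.
\end{proof}

\begin{cor}\label{cor:decay}
In each level, $D''$ has closed range in $L^2$. If $\alpha\in\Harm^k_p$, then $y^m\alpha\in L^2$ for every $m$.
\end{cor}

\begin{proof}
The function $y$ is proper on $Q$. By Lemma \ref{lem:hardy} and Rellich's theorem, the inclusion of $\mathrm{Dom}\,D''\cap\mathrm{Dom}\,D''^*$ in $L^2$ is compact. This implies that the range is closed.

Choose compactly supported cutoff functions $0\leq\chi_\nu\leq1$ with $\chi_\nu\to1$ and $|d\chi_\nu|\leq1$. Apply Lemma \ref{lem:hardy} to $\chi_\nu y^m\alpha$. Since $D''\alpha=D''^*\alpha=0$ and $|dy|\leq Cy$, we get $\|\chi_\nu y^{m+1}\alpha\|\leq C_m\|y^m\alpha\|$. Let $\nu\to\infty$ and use induction on $m$.
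\end{proof}

\subsection{Cohomology}\label{subsec:cohomology}

Write $\mc A(F_p\cK)$ and $\mc A(\Gr^F_p\cK)$ for the smooth Dolbeault resolutions on $Y$. On $Q$, their sections are forms of level at most $p$ with differential $D$, and forms of level $p$ with differential $D''$, respectively. By (H2), these forms have pointwise norm $O(|\sigma|^{\delta_0/2})$. Hence they are square integrable against any power of $\tau$.

\begin{lem}\label{lem:dolbeault}
The projection $\Phi$ induces an isomorphism $\mb H^k(Y,\Gr^F_p\cK)\cong\Harm^k_p$.
\end{lem}

\begin{proof}
Fix $N\gg0$. For $\delta\in\{0,\delta_0\}$, let $\mc F_\delta$ be the complex of sheaves on $Y$ consisting of measurable forms $u$ of level $p$ such that $u$ and $\bar\partial u$ are locally $L^2$ against the weight $\tau^N|\sigma|^{2\delta}$. The differential is $D''$; recall that $\theta$ is bounded. These sheaves are fine.

We claim that $\mc A(\Gr^F_p\cK)\to\mc F_\delta$ is a quasi-isomorphism. It suffices to show, for each $a$, that the $\bar\partial$-complex of $(a,\bullet)$-forms in $\mc F_\delta$ resolves $\Gr^F_p\cK^a$. This is a local statement, which we prove as in \cite[\S 3.1]{De}. We may replace the K\"ahler metric by $\omega_P$ and the weight by $e^{-N\psi}|z_1\cdots z_l|^{2\delta}$.

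The bundle $\omega_Q^{-1}\otimes\Omega^a_Q\otimes\Gr^F_{p+a-d}\cW$ has bounded curvature. With the weight included, its curvature is at least $\omega_P$ in the sense of Nakano. The complement of $E$ in a small polydisc is Stein. So the H\"ormander--Demailly theorem \cite[Chapter VIII, Theorem 6.1]{Dem} gives exactness in positive degrees.

In degree zero, write a holomorphic section of $\mc F_\delta$ in frames of $\Omega^a_Y(\log E)$ and $\pi^*\Gr^F\cV$. Its coefficients are holomorphic sections $u$ of $\Gr^F\cH$ that are $L^2$ against the weight. By the curvature bound, $|u|^2e^{N\psi}|z_1\cdots z_l|^{2\delta}$ is plurisubharmonic. The mean value inequality, on polydiscs with radii $|z_i|/2$ for $i\leq l$ and fixed radii for $i>l$, shows that this function is bounded. By (H2), $u$ lies in $\Gr^F\cH^{\geq-\delta}=\Gr^F\cH^{\geq0}$. This proves the claim.

Let $L$ be the unweighted $L^2$ complex of level $p$ on $Q$. We have inclusions
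\[
\Gamma(Y,\mc A(\Gr^F_p\cK))\subset\Gamma(Y,\mc F_0)\subset L\subset\Gamma(Y,\mc F_{\delta_0}).
\]
By closed range, $\Phi$ identifies $H^k(L)$ with $\Harm^k_p$. The composite of the three inclusions is a quasi-isomorphism, so the map in the lemma is injective. A harmonic form $\alpha$ lies in $\Gamma(Y,\mc F_0)$, by Corollary \ref{cor:decay} and the equation $\bar\partial\alpha=-\theta\alpha$. The first inclusion is a quasi-isomorphism, so the map is also surjective.
\end{proof}

By Lemmas \ref{lem:log} and \ref{lem:dolbeault},
\[
\Harm^k_p\cong H^{k-d}(\cB,\Gr^F_{p+c}\cM).
\]
So there are no non-zero harmonic forms of degree less than $d$. The operator $\Lambda^i$ preserves harmonic forms and is pointwise injective on forms of degree $d+i$. Hence there are none of degree greater than $d$ either, and every harmonic $d$-form is primitive. This proves the vanishing in Proposition \ref{prop:generic}.

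An element of $F_{p+c}\Gamma(\cM)$ is represented by a closed global section $\alpha$ of $\mc A^d(F_p\cK)$. The form $\Phi\alpha$ depends only on that element, by integration by parts. We obtain compatible maps
\begin{equation}\label{eq:Phi}
\Phi\colon F_{p+c}\Gamma(\cM)\longrightarrow\bigoplus_{q\leq p}\Harm^d_q .
\end{equation}
By the vanishing just proved, their graded pieces are the isomorphisms of Lemma \ref{lem:dolbeault}. So \eqref{eq:Phi} is an isomorphism for every $p$.

\subsection{The polarization}\label{subsec:polarization}

For $L^2$ forms of degree $d$, put
\[
I(\alpha,\beta)=i^{d^2}\int_QS_\cW(\alpha\wedge\bar\beta).
\]
Forms in $A^{a,b}(\cW_q)$ with different $(a,b,q)$ are orthogonal for $I$. On primitive forms in $A^{a,b}(\cW_q)$, the pointwise Hodge--Riemann relation shows that $I$ is definite of sign $(-1)^{b+q}$. Since $a+b=d$, the level of such a form is $b+q$. Hence
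\begin{equation}\label{eq:HR}
\text{the spaces $\Harm^d_p$ are $I$-orthogonal, and $(-1)^pI>0$ on $\Harm^d_p$.}
\end{equation}
Two lemmas will transfer this to $\Gamma(\cM)$.

\begin{lem}\label{lem:projection}
If $\alpha,\beta$ are $D$-closed $L^2$ forms of degree $d$ and level at most $p$, then $I(\alpha,\beta)=I(\Phi\alpha,\Phi\beta)$.
\end{lem}

\begin{proof}
Let $B$ be the $L^2$ closure of the space of forms $Du$, with $u$ compactly supported of degree $d-1$ and level at most $p$. Then $B$ is $I$-orthogonal to closed $L^2$ forms and $L^2$-orthogonal to harmonic forms. It therefore suffices to show that the component $\alpha'=\sum_{q\leq p}\alpha'_q$ of $\alpha$ that is $L^2$-orthogonal to $B$ is harmonic.

We compute with distributions. We have $D\alpha'=0$, and in particular $D''\alpha'_p=0$. The components of $D^*\alpha'$ of level at most $p$ vanish, so $D^*\alpha'=D'^*\alpha'_p$. Hence
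\[
2\Delta\alpha'=DD'^*\alpha'_p=D'D'^*\alpha'_p-D'^*D''\alpha'_p=D'D'^*\alpha'_p .
\]
The right side has level $p$, so $\alpha'_q$ is harmonic for $q<p$. The level $p$ component of $D^*\alpha'$ now gives $D''^*\alpha'_p=-D'^*\alpha'_{p-1}=0$. Thus $\alpha'_p$ is harmonic too.
\end{proof}

\begin{lem}\label{lem:compare}
There is a constant $C>0$ such that $I(\alpha,\beta)=C\,\Gamma(S)(v,v')$ whenever closed sections $\alpha,\beta$ of $\mc A^d(F_p\cK)$ represent $v,v'\in\Gamma(\cM)$.
\end{lem}

\begin{proof}
We localize the statement. Let $\Omega\subset\cB$ be open and $v,v'\in F_{p+c}\cM(\Omega)$. By Lemma \ref{lem:log}, these are represented by closed sections $\alpha,\beta$ of $\mc A^d(F_p\cK)$ over $\pi^{-1}\Omega$. For a smooth section $\eta$ of $\mc E_\lambda$ with compact support in $\Omega$, put
\[
\langle\eta,S'(v,v')\rangle=i^{d^2}\int_Q(S_\cH\otimes S^\eta)(\alpha\wedge\bar\beta).
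\]
The integral converges absolutely and is bounded by a $C^m$ norm of $\eta$, for some $m$ depending on $p$. The pairing $S_\cH\otimes S^\eta$ is flat for every $\eta$. So a change of representatives changes the integrand by $d\xi$, where both $\xi$ and $d\xi$ are integrable. Since $Q$ is complete, $\int_Qd\xi=0$. Thus $S'$ is a well-defined distribution-valued pairing on $\cM$. By \eqref{eq:transpose}, it is $\cD_\lambda\otimes\overline{\cD_\lambda}$-linear.

Over $U$, take coordinates with $Q=\{z_{d+1}=\dots=z_{d+c}=0\}$, and write $\eta$ as a function $\eta_0$ times the Euclidean volume form. The module $\cM|_U$ is generated by $\cH\otimes\omega_Q\otimes\omega_\cB^{-1}$, and such a generator is its own representative, as a holomorphic $d$-form with values in $\cH\otimes F_0\cV$. Trivialize $\omega_Q\otimes\omega_\cB^{-1}$ by the coordinates. Then $\langle\eta,S'(m,m')\rangle$ is a positive universal constant times
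\[
\int_QS_\cH(m,m')\,\eta_0\,d\mathrm{vol}_{\mathrm{Eucl}} .
\]
The same is true of $\langle\eta,S(m,m')\rangle$, by the formula for the polarization of a closed pushforward \cite[\S 3.1]{DV1}. Hence $S'=CS$ on $U$ with $C>0$. A sesquilinear pairing on an intermediate extension is determined by its restriction to $U$ \cite[\S 3.1]{DV1}, so $S'=CS$ on $\cB$. Now take $\Omega=\cB$ and $\eta=\kappa$.
\end{proof}

By Lemmas \ref{lem:projection} and \ref{lem:compare}, the filtered isomorphism \eqref{eq:Phi} takes $C\,\Gamma(S)$ to $I$. Proposition \ref{prop:generic} now follows from \eqref{eq:HR}.

\section{Proof of Theorem \ref{thm:main2}}\label{sec:proof2}

We keep the notation of \S\ref{subsec:log}, with $\lambda\in\cC$, and drop the assumption that $\cH$ is generic. For real $t$, let $f^t\cH$ be the polarized $(\lambda+t\varphi)$-twisted variation of \cite[\S 3.2]{DV1}. It has the same filtered bundle as $\cH$. In a chart, its connection is changed by $t\,d\log f$ and its polarization is multiplied by $|f|^{2t}$. Since $\cC$ is open, $\lambda+t\varphi\in\cC$ for small $|t|$.

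The following is a form of the semi-continuity in \cite[Theorem 1.1]{DV3}.

\begin{lem}\label{lem:deform}
For small $t>0$, the variations $f^{\pm t}\cH$ are generic, and for all $i$ and $p$,
\[
H^i(\cB,\Gr^F_pj_*\cH)\cong H^i(\cB,\Gr^F_pj_*f^t\cH),\qquad
H^i(\cB,\Gr^F_pj_!\cH)\cong H^i(\cB,\Gr^F_pj_!f^{-t}\cH).
\]
In particular, these groups vanish for $i>0$.
\end{lem}

\begin{proof}
Let $m_i>0$ be the order of $\pi^*f$ along $E_i$. Passing to $f^{\pm t}\cH$ shifts the eigenvalues of the residue along $E_i$ by $\pm tm_i$. For small $t>0$, the lattices $f^t\cH^{\geq0}$ and $f^{-t}\cH^{>0}$ therefore have all eigenvalues in $(0,1)$. The graded Higgs sheaf $\Gr^F\cV=\mathrm{Sym}(T_\cB)\otimes\omega_\cB^{-1}$ does not depend on the twist. The extra term $\pm t\,d\log f$ in the differential maps $F_p\cK$ to $F_{p-1}\cK$. Hence
\[
\Gr^F\cK_*(\cH)=\Gr^F\cK(f^t\cH),\qquad \Gr^F\cK_!(\cH)=\Gr^F\cK(f^{-t}\cH).
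\]
Apply Lemma \ref{lem:log} and Proposition \ref{prop:generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
We use induction on the dimension of the support. Since $F_p$ is exact, we may assume that $\cM=j_{!*}\cH$ is irreducible. The kernel $\cN$ of the surjection $j_!\cH\to\cM$ is zero or has support of smaller dimension. For $i>0$, consider the exact sequence
\[
H^i(\cB,F_pj_!\cH)\to H^i(\cB,F_p\cM)\to H^{i+1}(\cB,F_p\cN).
\]
The first term vanishes by Lemma \ref{lem:deform} and the last by induction.
\end{proof}

\section{Proof of Theorem \ref{thm:main1}}\label{sec:proof1}

It remains to prove that \eqref{itm:a} implies \eqref{itm:b}. Let $\lambda\in\cC$ and let $\cM=j_{!*}\cH$ be as in \S\ref{subsec:log}. We argue by induction on $d$, for all choices of $U_{\mb R}$ at once. If $d=0$, then $\cH$ is generic and we are done. We recall the Jantzen forms in \S\ref{subsec:jantzen}, obtain semidefiniteness in \S\ref{subsec:limit}, and prove definiteness in \S\ref{subsec:maximum}.

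\subsection{Jantzen forms}\label{subsec:jantzen}

For a formal variable $s$, put
\[
\cP=j_*f^s\cH[[s]],\qquad \cP_!=j_!f^s\cH[[s]].
\]
We need the following results of \cite[\S\S 3.3, 7.2--7.4]{DV1}, which build on \cite{BB}.

The map $\cP_!\to\cP$ is injective, and its cokernel is killed by a power of $s$. Each $\cP/s^m\cP$ is a monodromic mixed Hodge module in which $s$ has Hodge degree $1$; it is an iterated extension of Tate twists of $j_*\cH$. For $k\geq0$ let
\[
\cP_k=\{v\in\cP\mid s^kv\in\cP_!\}.
\]
For large $m$, the quotient $\cP_k/s^m\cP$ is a mixed Hodge submodule of $\cP/s^m\cP$. The images $J_k$ of the $\cP_k$ in $j_*\cH$ form the Jantzen filtration, with $J_{-1}=0$ and $J_0=\cM$.

Meromorphic continuation of $|f|^{2s}S$ defines a Hermitian pairing on $\cP$, with $\bar s=s$, which has no pole at $s=0$ if one argument lies in $\cP_!$. Multiplying it by $s^k$ and setting $s=0$ defines a form $S_k$ on $\Gr^J_kj_*\cH$, and $S_0=S$. By \cite[Theorem 7.4]{DV1} and its proof, $\Gr^J_kj_*\cH$ is pure of weight $w+k$ and is polarized by $(-1)^kS_k$.

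For $k>0$ this module is supported on $Z-Q$. The induction hypothesis therefore gives:
\begin{equation}\label{eq:induction}
\text{$\Gamma(S_k)$ is non-degenerate on $F_q\Gamma(\Gr^J_kj_*\cH)$ for all $q$ and all $k>0$.}
\end{equation}

\subsection{Passing to the limit}\label{subsec:limit}

\begin{lem}\label{lem:basis}
Fix $p$. There are finitely many polynomials $v_a(s)\in\Gamma(U,\cM)[s]$, and integers $p_a\leq p$ and $k_a\geq0$, with the following properties for all $q\leq p$ and $k\geq 0$.
\begin{enumerate}
\item\label{itm:basis1} $f^sv_a(s)$ is a section of $\cP_{k_a}$.
\item\label{itm:basis2} The $v_a(0)$ with $p_a\leq q$ and $k_a=k$ give a basis of $F_q\Gamma(\Gr^J_kj_*\cH)$.
\item\label{itm:basis3} For small $t>0$, the $f^tv_a(t)$ with $p_a\leq q$ form a basis of $F_q\Gamma(j_*f^t\cH)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a basis $v_a$ of $F_p\Gamma(j_*\cH)$ adapted to both $F$ and $J$, with degrees $p_a$ and $k_a$. It has property \eqref{itm:basis2} by Theorem \ref{thm:main2}.

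Take $m$ so large that $s^m\cP\subset\cP_!$ and $F_{p-m}\cM=0$. The kernel of $\cP_k/s^m\cP\to J_k$ is an iterated extension of objects of $\mhm_\lambda(\cB)$. By Theorem \ref{thm:main2}, we can lift $v_a$ to a global section of $F_{p_a}(\cP_{k_a}/s^m\cP)$. Write the lift as $f^sv_a(s)$ with $\deg v_a(s)<m$. Then \eqref{itm:basis1} holds.

We next check that $f^tv_a(t)\in F_{p_a}j_*f^t\cH$ for $t>0$. Work in a chart. Let $i$ be the graph embedding of $f$, with new coordinate $\zeta$, and put $\cN=i_*j_*\cH$. The formula for the Hodge filtration of a $*$-extension \cite[\S 5.2]{DV1} reads
\begin{equation}\label{eq:star}
F_q\cN=\sum_{r\geq0}\partial_\zeta^r\bigl(V^{\geq-1}\cN\cap F^\circ_{q-r}\cN\bigr),
\end{equation}
where $F^\circ_q$ denotes the sections that lie in $F_q$ away from $\zeta=0$. The same formula holds for $i_*(\cP/s^m\cP)=\zeta^s\cN[s]/s^m$ and for $i_*j_*f^t\cH=\zeta^t\cN$. In the first of these modules, $V^{\geq-1}$ is $\zeta^s(V^{\geq-1}\cN)[s]/s^m$ and $F^\circ_q$ is $\sum_ns^n\zeta^sF^\circ_{q-n}\cN$. In the second, $V^{\geq-1}$ contains $\zeta^tV^{\geq-1}\cN$, because $t>0$.

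A section lies in $F_q$ exactly when its image under the graph embedding lies in $F_{q+1}$. So the image of $f^sv_a(s)$ is locally
\[
\sum_{r,n}s^n\partial_\zeta^r(\zeta^su_{rn})\pmod{s^m},\qquad u_{rn}\in V^{\geq-1}\cN\cap F^\circ_{p_a+1-r-n}\cN .
\]
By the choice of $m$, only terms with $r+n<m$ occur. After removing the factor $\zeta^s$, both sides are polynomials in $s$ of degree less than $m$, so the congruence is an equality. Setting $s=t$ and using \eqref{eq:star} for $\zeta^t\cN$ proves the assertion.

The $v_a(t)$ are linearly independent for small $t$, since they are so at $t=0$. By Lemma \ref{lem:deform}, $F_q\Gamma(j_*f^t\cH)$ and $F_q\Gamma(j_*\cH)$ have the same dimension. This proves \eqref{itm:basis3}.
\end{proof}

\begin{prop}\label{prop:semi}
If $\Gamma(S)$ is non-degenerate on $F_{p-1}\Gamma(\cM)$, then $(-1)^{p-c}\Gamma(S)$ is positive semidefinite on $F_p\cap F_{p-1}^\perp$.
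\end{prop}

\begin{proof}
Take $\kappa_{\lambda+s\varphi}$ to be $\kappa_\lambda$ times the $s$-th power of a positive invariant section of $|\cL_{-\varphi}|^2$. Consider the meromorphic functions
\[
G_{ab}(s)=\bigl\langle\kappa_{\lambda+s\varphi},\,|f|^{2s}S(v_a(s),v_b(s))\bigr\rangle .
\]
The polarization of an intermediate extension is given by analytic continuation \cite[\S 3.1]{DV1}. So, for small $t>0$, the matrix $G(t)$ is the Gram matrix of the integrated polarization on $F_p\Gamma(j_*f^t\cH)$ in the basis of Lemma \ref{lem:basis}.

By Lemma \ref{lem:basis}\eqref{itm:basis1}, the pole of $G_{ab}$ at $0$ has order at most $\min(k_a,k_b)$. Hence the rescaled Gram matrix
\[
\tilde G_{ab}(t)=t^{(k_a+k_b)/2}G_{ab}(t)
\]
has a limit as $t\to0^+$. The limit is block diagonal, and its $k$-th block is the Gram matrix of $\Gamma(S_k)$ on $F_p\Gamma(\Gr^J_kj_*\cH)$.

By \eqref{eq:induction} and the hypothesis, the principal submatrix with indices $p_a\leq p-1$ is invertible in the limit. Its Schur complement in $\tilde G(t)$ is therefore continuous at $t=0$. This Schur complement is the matrix of the form on $F_p\cap F_{p-1}^\perp$, so it is $(-1)^{p-c}$-definite for $t>0$ by Proposition \ref{prop:generic}. Its limit is semidefinite of the same sign, and the block $k=0$ gives the result.
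\end{proof}

\subsection{The maximum principle}\label{subsec:maximum}

For $g\in X=G/U_{\mb R}$, define a form on $\Gamma(\cM)$ by
\[
S_g(v,v')=\langle g\kappa,S(v,v')\rangle .
\]
This is $\Gamma(S)$ for the compact form $gU_{\mb R}g^{-1}$, and it depends smoothly on $g$. Let $\varepsilon=(-1)^{p-c}$. We prove by induction on $p$ that, for all $g$, the form $S_g$ is non-degenerate on $F_p=F_p\Gamma(\cM)$ and $\varepsilon$-definite on $F_p\cap F_{p-1}^\perp$. There is nothing to prove for $p\ll0$.

Assume the statement for $p-1$, and let $\Pi_g\colon\Gamma(\cM)\to F_{p-1}$ be the $S_g$-orthogonal projection. For $v\in F_p$ put $v_g=v-\Pi_gv$. By Proposition \ref{prop:semi},
\[
h_g(v,v')=\varepsilon S_g(v_g,v'_g)
\]
is a positive semidefinite form on $F_p/F_{p-1}$ for every $g$. We must show that it is definite. Fix $v\in F_p$ not in $F_{p-1}$, and consider the smooth function $u(g)=h_g(v,v)\geq0$ on $X$.

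Give $X$ the invariant Riemannian metric defined by $(\,,\,)$. The geodesics through $g$ are $g(t)=\exp(t\xi)g$ with $\xi\in\Ad(g)(i\mf u_{\mb R})$, and such $\xi$ are self-adjoint for $S_g$. From
\[
\frac{d}{dt}S_{g(t)}(x,x')=-S_{g(t)}(\xi x,x')-S_{g(t)}(x,\xi x')
\]
we obtain
\[
S_{g(t)}(x,x')=S_g(x,x')-2tS_g(\xi x,x')+2t^2S_g(\xi^2x,x')+O(t^3).
\]
Since $v_g$ is $S_g$-orthogonal to $F_{p-1}$, it follows that
\begin{equation}\label{eq:derivative}
v_g-v_{g(t)}=\Pi_{g(t)}v_g=-2t\,\Pi_g\xi v_g+O(t^2).
\end{equation}
We also have $\varepsilon u(g(t))=S_{g(t)}(v_g,v_g)-S_{g(t)}(\Pi_{g(t)}v_g,\Pi_{g(t)}v_g)$. Differentiate twice and sum over an orthonormal basis $\xi_a$ of $\Ad(g)(i\mf u_{\mb R})$. The element $\sum_a\xi_a^2$ is the Casimir of $\mf g$, which acts on $\Gamma(\cM)$ by a scalar $\chi$. The Laplacian of $u$ is therefore
\begin{equation}\label{eq:laplace}
\Delta_Xu=4\chi u-8\varepsilon\sum_aS_g(\Pi_g\xi_av_g,\Pi_g\xi_av_g).
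\end{equation}

For $x\in F_{p-1}$ we have $\xi_ax\in F_p$, and
\[
S_g(\Pi_g\xi_av_g,x)=S_g(v_g,\xi_ax)=\varepsilon h_g(v,\xi_ax).
\]
Apply the Cauchy--Schwarz inequality for the semidefinite form $h_g$. Since $S_g$ is non-degenerate on the finite dimensional space $F_{p-1}$, we get
\begin{equation}\label{eq:CS}
\|\Pi_g\xi_av_g\|^2\leq Cu(g)
\end{equation}
for any fixed norm on $F_{p-1}$, with $C$ locally uniform in $g$. By \eqref{eq:laplace} and \eqref{eq:CS}, the non-negative function $u$ locally satisfies $\Delta_Xu\leq C'u$ with $C'\geq0$. By Hopf's strong maximum principle \cite[Theorem 3.5]{GT}, its zero set is open. As $X$ is connected, either $u>0$ everywhere or $u\equiv0$.

Suppose that $u\equiv0$. By \eqref{eq:CS} and \eqref{eq:derivative}, the vector $v_g$ is then independent of $g$. Call it $v_0$; it is non-zero because $v\notin F_{p-1}$. We have
\[
\langle g\kappa,S(v_0,v_0)\rangle=\varepsilon u(g)=0\qquad\text{for all $g$},
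\]
so $S(v_0,v_0)=0$ by Lemma \ref{lem:dense}. But $v_0$ generates the irreducible $\cD_\lambda$-module $\cM$. Hence $S=0$, which is impossible for a polarization.

Thus $h_g$ is positive definite for all $g$. This completes the induction on $p$, and with it the induction on $d$ and the proof of Theorem \ref{thm:main1}. \qed

\begin{thebibliography}{ALTV}

\bibitem[ALTV]{ALTV} J. Adams, M. van Leeuwen, P. Trapa and D. Vogan, \emph{Unitary representations of real reductive groups}, Ast\'erisque \textbf{417} (2020).

\bibitem[A]{A} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Mathematical Notes 29, Princeton University Press, 1982.

\bibitem[BB]{BB} A. Beilinson and J. Bernstein, \emph{A proof of Jantzen conjectures}, Adv. Soviet Math. \textbf{16}, Part 1 (1993), 1--50.

\bibitem[CKS]{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. \textbf{87} (1987), 217--252.

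\bibitem[CA]{CA} S. Chaves Aguilar, \emph{The Schmid--Vilonen conjecture for Verma modules of highest antidominant weight and discrete series representations}, Ph.D. thesis, University of Chicago, 2022.

\bibitem[DV1]{DV1} D. Davis and K. Vilonen, \emph{Mixed Hodge modules and real groups}, Adv. Math. (2025); arXiv:2202.08797.

\bibitem[DV2]{DV2} D. Davis and K. Vilonen, \emph{Hodge filtrations on tempered Hodge modules}, arXiv:2206.09091.

\bibitem[DV3]{DV3} D. Davis and K. Vilonen, \emph{Unitary representations of real groups and localization theory for Hodge modules}, arXiv:2309.13215.

\bibitem[Del]{Del} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[De]{De} Y. Deng, \emph{On the nilpotent orbit theorem of complex variations of Hodge structure}, arXiv:2203.04266.

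\bibitem[DH]{DH} Y. Deng and F. Hao, \emph{Vanishing theorem for tame harmonic bundles via $L^2$-cohomology}, arXiv:1912.02586.

\bibitem[Dix]{Dix} J. Dixmier, \emph{Enveloping algebras}, Grad. Stud. Math. 11, Amer. Math. Soc., 1996.

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[H]{H} J. Humphreys, \emph{Representations of semisimple Lie algebras in the BGG category $\mathcal O$}, Grad. Stud. Math. 94, Amer. Math. Soc., 2008.

\bibitem[KK]{KK} M. Kashiwara and T. Kawai, \emph{The Poincar\'e lemma for variations of polarized Hodge structure}, Publ. RIMS \textbf{23} (1987), 345--407.

\bibitem[Ko]{Ko} R. Kobayashi, \emph{K\"ahler--Einstein metric on an open algebraic manifold}, Osaka J. Math. \textbf{21} (1984), 399--418.

\bibitem[Mo]{Mo} T. Mochizuki, \emph{Asymptotic behaviour of tame nilpotent harmonic bundles with trivial parabolic structure}, J. Differential Geom. \textbf{62} (2002), 351--559.

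\bibitem[SS]{SS} C. Sabbah and C. Schnell, \emph{The MHM project}, book in preparation.

\bibitem[S1]{S1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS \textbf{24} (1988), 849--995.

\bibitem[S2]{S2} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS \textbf{26} (1990), 221--333.

\bibitem[SV1]{SV} W. Schmid and K. Vilonen, \emph{Hodge theory and unitary representations of reductive Lie groups}, in Frontiers of mathematical sciences, International Press, 2011; arXiv:1206.5547.

\bibitem[SV2]{SV2} W. Schmid and K. Vilonen, \emph{Hodge theory and unitary representations, in the example of $\mathrm{SL}(2,\mathbb R)$}, arXiv:1506.00200.

\bibitem[Z]{Z} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979), 415--476.

\end{thebibliography}

\end{document}
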